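\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{Bestvina--Brady kernels in hyperbolic Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the finiteness properties of any Bestvina--Brady group are realised by a subgroup of a hyperbolic right-angled Coxeter group. As applications, we find a subgroup of a hyperbolic group that is of type \(\FP\) but not finitely presented, and another that has a finite two-dimensional classifying space but is not hyperbolic.
\end{abstract}

\maketitle

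\section{Introduction}

A group \(N\) is of \emph{type \(\F_k\)} if it has a classifying space with finite \(k\)-skeleton, and of \emph{type \(\F\)} if it has a finite classifying space. Given a nonzero commutative ring \(R\), it is of \emph{type \(\FP_k(R)\)} if the trivial \(RN\)-module \(R\) has a projective resolution that is finitely generated in degrees at most \(k\), and of \emph{type \(\FP(R)\)} if \(R\) has a finitely generated projective resolution of finite length. The ring is omitted when it is \(\ZZ\). Types \(\F_1\) and \(\F_2\) mean finitely generated and finitely presented.

Bestvina and Brady separated these properties with a single construction \cite{BB}. To a finite flag complex \(Y\) they associated a normal subgroup of a right-angled Artin group, whose finiteness properties are determined by the connectivity of \(Y\). When \(Y\) is acyclic but not simply connected, this group is of type \(\FP\) and is not finitely presented. Their ambient groups contain \(\ZZ^2\) as soon as \(Y\) has an edge.

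It is much harder to find such behaviour inside a hyperbolic group. Subgroups of type \(\F_k\) but not \(\F_{k+1}\) were constructed by Rips for \(k=1\) \cite{Rips}, by Brady for \(k=2\) \cite{Brady}, by Llosa Isenrich, Martelli and Py for \(k=3\) \cite{LMP}, and by Llosa Isenrich and Py for all \(k\), using complex hyperbolic lattices \cite{LP}. Kropholler and Vigolo found subgroups of type \(\FP_2\) that are not finitely presented \cite{KV}. To our knowledge it has remained open whether such a subgroup can be of type \(\FP\). In this paper we show that it can, by proving a hyperbolic version of the whole Bestvina--Brady theorem.

We use a method for separating products of subgroups, a subject that goes back to Ribes and Zalesskii \cite{RZ}. Mineh and Spriano \cite{MS} treat a product by amalgamating finite index subgroups of consecutive factors. Either a factor can then be dropped, and induction applies, or one obtains a path that makes progress locally and so cannot close up. Together with an induction on rank due to Otto \cite{Otto}, a similar dichotomy lets us glue finitely many copies of a complex \(T\), without creating squares, so that the copies outnumber the top-dimensional simplices of their union. Filling in one simplex without squares creates unwanted homology, but we can move all of this homology into a complex \(T\) that depends only on the dimension. Thus every simplex can be given its own copy of \(T\), inside the very complex that is being filled.

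\begin{thm}\label{thm:main}
Let \(Y\) be a nonempty finite simplicial complex. There are a hyperbolic right-angled Coxeter group \(W\), a finite index subgroup \(G\leqslant W\) of cohomological dimension at most \(\dim Y+1\), and an epimorphism \(G\to\ZZ\) whose kernel \(N\) satisfies the following for all \(k\geq1\) and all nonzero commutative rings \(R\):
\begin{enumerate}
\item \(N\) is of type \(\FP_k(R)\) if and only if \(\widetilde H_i(Y;R)=0\) for all \(i<k\), and of type \(\FP(R)\) if and only if \(Y\) is \(R\)-acyclic;
\item \(N\) is of type \(\F_k\) if and only if \(Y\) is \((k-1)\)-connected, and of type \(\F\) if and only if \(Y\) is contractible.
\end{enumerate}
\end{thm}

Gersten proved that in a hyperbolic group of cohomological dimension two, every subgroup of type \(\FP_2\) is hyperbolic \cite{Gersten}. The dimensions in the next statement are therefore the smallest possible.

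\begin{cor}\label{cor:FP}
There is a hyperbolic group of cohomological dimension three with a subgroup of cohomological dimension two that is of type \(\FP\) but is not finitely presented.
\end{cor}

Italiano, Martelli and Migliorini found the first non-hyperbolic subgroup of type \(\F\) in a hyperbolic group \cite{IMM}. It has dimension four. An example of rational cohomological dimension either two or three appears in \cite{FLS}. We obtain every dimension other than one, where such groups are free.

\begin{cor}\label{cor:F}
For each \(n\geq2\), some hyperbolic right-angled Coxeter group has a non-hyperbolic subgroup of cohomological dimension \(n\) with a finite \(n\)-dimensional classifying space. In particular, there is a finite aspherical \(2\)-complex whose fundamental group is not hyperbolic and contains no Baumslag--Solitar group.
\end{cor}

The maps to \(\ZZ\) are defined using the states of Jankiewicz, Norin and Wise \cite{JNW}. Our construction also shows that their kind of fibration can always be achieved by enlarging the group.

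\begin{cor}\label{cor:embed}
Every hyperbolic right-angled Coxeter group is a special subgroup of a hyperbolic right-angled Coxeter group that virtually maps onto \(\ZZ\) with kernel of type \(\F\).
\end{cor}

\section{Preliminaries}

Complexes are finite and simplicial unless stated otherwise. The empty set counts as a simplex, and \(|\sigma|\) is the number of vertices of \(\sigma\). We write \(\ast\) for the join, and \(X-A\) for the subcomplex of \(X\) induced on the vertices outside \(A\).

\begin{defn}[No-square complex]
A \emph{square} is an induced cycle of length four. A complex is \emph{no-square} if it is flag and has no squares. An induced subcomplex \(A\subseteq X\) is \emph{convex} if, for each vertex outside \(A\), its neighbours in \(A\) span a simplex.
\end{defn}

Convexity is transitive. Joining with a simplex preserves both the no-square condition and convex inclusions. The right-angled Coxeter group \(W_L\) with nerve \(L\) is hyperbolic exactly when \(L\) is no-square \cite[Chapter 12]{Davis}.

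\begin{lemma}\label{lem:glue}
Let \(L=M\cup Z_1\cup\dots\cup Z_m\) be a union of no-square complexes, where \(B_i=M\cap Z_i\) is induced in both \(M\) and \(Z_i\), and \(Z_i\cap Z_j\subseteq M\) for \(i\neq j\). Let \(T_i\subseteq B_i\) be convex subcomplexes of \(M\) whose pairwise intersections are simplices. Suppose that for each vertex of \(Z_i-B_i\), its neighbours in \(B_i\) either span a simplex or lie in \(T_i\). Then \(L\) is no-square.

In particular, if each \(B_i\) is convex in \(Z_i\), then \(L\) is no-square and \(M\) is convex in \(L\).
\end{lemma}

\begin{proof}
The complexes \(M\) and \(Z_i\) are induced in \(L\), and all neighbours of a vertex of \(Z_i-B_i\) lie in \(Z_i\). Hence \(L\) is flag. A square in \(L\) must contain a vertex \(u\) of some \(Z_i-B_i\), and the opposite vertex \(b\) must lie outside \(Z_i\). The other two vertices are then nonadjacent neighbours of \(u\) in \(B_i\), so they lie in \(T_i\). If \(b\in M\), this contradicts convexity of \(T_i\). If \(b\in Z_j-B_j\), they also lie in \(T_j\), whereas \(T_i\cap T_j\) is a simplex. For the last statement take \(T_i=\varnothing\).
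\end{proof}

Let \(H\) be the free product of groups of order two generated by a finite set \(S\). For a quotient \(Q\) of \(H\) and \(\alpha\subseteq S\), write \(Q_\alpha\) for the subgroup generated by \(\alpha\). The next statement is a strong form of separability for products of the subgroups \(H_\alpha\). It is a reformulation of a theorem of Otto \cite{Otto}, and the induction on rank below is his. We include a proof, whose dichotomy resembles that of \cite{MS}.

\begin{prop}\label{prop:products}
There is a finite quotient \(Q\) of \(H\), through which \(H\to(\ZZ/2)^S\) factors, such that:
\begin{enumerate}
\item \(Q_\alpha\cap Q_\beta=Q_{\alpha\cap\beta}\) for all \(\alpha,\beta\subseteq S\);
\item if \(l\leq4\) and \(q_1\cdots q_l=1\) with \(q_i\in Q_{\alpha_i}\), then the \(q_i\) have lifts \(h_i\in H_{\alpha_i}\) with \(h_1\cdots h_l=1\).
\end{enumerate}
\end{prop}

\begin{proof}
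For a finite quotient \(Q\), a \emph{\(Q\)-chain} of type \((\alpha_1,\dots,\alpha_l)\), where \(l\leq4\), is a right \(H\)-set \(\Omega=\Omega_1\cup\dots\cup\Omega_l\) such that:
\begin{itemize}
\item \(\Omega_i\) is an \(H_{\alpha_i}\)-orbit isomorphic to \(Q_{\alpha_i}\);
\item \(\Omega_i\cap\Omega_{i+1}\) is one \(H_{\alpha_i\cap\alpha_{i+1}}\)-orbit, and \(\Omega_i\cap\Omega_j=\varnothing\) when \(|i-j|>1\);
\item a generator \(s\) only moves points of those \(\Omega_i\) with \(s\in\alpha_i\).
\end{itemize}
Such a chain encodes an amalgam of conjugates of the finite index subgroups \(\ker(H_{\alpha_i}\to Q)\) of the factors. Its \emph{rank} is \(\max|\alpha_i|\).

Put \(Q^0=(\ZZ/2)^S\). Let \(Q^{k+1}\) be the quotient of \(H\) by the kernel of its action on \(Q^k\) and on all \(Q^k\)-chains of rank at most \(k\). There are finitely many such chains up to isomorphism, so \(Q^{k+1}\) is finite. We claim that \(Q^{k+1}_\beta\to Q^k_\beta\) is an isomorphism whenever \(|\beta|\leq k\).

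This is trivial for \(k=0\), so let \(k\geq1\). By induction, every \(Q^k\)-chain of rank less than \(k\) is a \(Q^{k-1}\)-chain, and so \(Q^k\) acts on it. Chains with \(l=1\) give, for \(|\alpha|<k\), a retraction \(Q^k\to Q^k_\alpha\) killing the other generators. Consequently
\begin{equation}\label{eq:intersect}
Q^k_\alpha\cap Q^k_{\alpha'}=Q^k_{\alpha\cap\alpha'}\qquad\text{whenever }|\alpha\cup\alpha'|\leq k.
\end{equation}
Let \(\Omega\) be a \(Q^k\)-chain of rank at most \(k\). By \eqref{eq:intersect}, an \(H_{\beta\cap\alpha_i}\)-orbit in \(\Omega_i\) meets \(\Omega_{i\pm1}\) in at most one \(H_{\beta\cap\alpha_i\cap\alpha_{i\pm1}}\)-orbit. It therefore meets at most one \(H_{\beta\cap\alpha_{i\pm1}}\)-orbit of \(\Omega_{i\pm1}\). Thus any \(H_\beta\)-orbit \(O\subseteq\Omega\), with the generators outside \(\beta\) made to act trivially, is a \(Q^k\)-chain of type \((\beta\cap\alpha_i)\), where \(i\) ranges over an interval. If its rank is less than \(k\), then \(Q^k\) acts on it. Otherwise \(\beta\subseteq\alpha_i\) and \(O\subseteq\Omega_i\) for some \(i\). In both cases \(H_\beta\) acts on \(O\) through \(Q^k_\beta\), which proves the claim.

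Take \(Q=Q^{|S|}\). By the claim, \(Q\) acts on every \(Q\)-chain, and (1) follows from \eqref{eq:intersect}. We prove (2) by induction on \(l\). For \(l\leq2\) it follows from (1), so assume \(l\geq3\).

\medskip
\underline{\emph{Case 1:}} for some \(1<i<l\) we have \(q_i=ab\) with \(a\in Q_{\alpha_{i-1}\cap\alpha_i}\) and \(b\in Q_{\alpha_i\cap\alpha_{i+1}}\).

Absorb \(a\) and \(b\) into the neighbouring factors, and lift the shorter relation by induction. Choose lifts \(\tilde a\in H_{\alpha_{i-1}\cap\alpha_i}\) and \(\tilde b\in H_{\alpha_i\cap\alpha_{i+1}}\). Replacing the lifts \(h,h'\) of \(q_{i-1}a\) and \(bq_{i+1}\) by \(h\tilde a^{-1},\tilde a\tilde b,\tilde b^{-1}h'\) gives the required relation.

\medskip
\underline{\emph{Case 2:}} there is no such \(i\).

Take copies \(\Omega_i\) of \(Q_{\alpha_i}\), and identify \(q_ia\in\Omega_i\) with \(a\in\Omega_{i+1}\) for all \(a\in Q_{\alpha_i\cap\alpha_{i+1}}\). The two glued subsets of each middle piece are disjoint, so this is a \(Q\)-chain. The element \(q_1\cdots q_l=1\) moves \(1\in\Omega_1\) into \(\Omega_l\), which is disjoint from \(\Omega_1\). Hence this case does not occur.
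\end{proof}

We apply this to the basic construction of \cite[Chapter 5]{Davis}. Finite quotients of such developments were used to build high-dimensional no-square complexes by Januszkiewicz and \'Swi\c{a}tkowski \cite{JS} and by Osajda \cite{Osajda}.

Let \(T\) be no-square, and let \((\sigma_s)_{s\in S}\) be a finite family of its simplices, with repetitions allowed. Let \(o\ast T\) be the cone on \(T\), and put \(\alpha(\tau)=\{s:\tau\subseteq\sigma_s\}\) for each nonempty simplex \(\tau\) of this cone. With \(Q\) as above, let \(\widehat U\) be the flag complex with vertices \(qv=(qQ_{\alpha(v)},v)\) and edges \(\{qv,qv'\}\), where \(q\in Q\) and \(\{v,v'\}\) is an edge of \(o\ast T\). The link of \(qo\) is a copy \(qT\) of \(T\), called a \emph{chamber}. Let \(U\) be obtained from \(\widehat U\) by deleting all the vertices \(qo\).

\begin{lemma}\label{lem:development}
With this notation, the following are true:
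\begin{enumerate}
\item \(\widehat U\) is no-square, \(qT\) is convex in \(\widehat U-qo\), and \(qT\cap q'T\) is a simplex whenever \(q\neq q'\);
\item each nonempty simplex of \(U\) has the form \(q\tau\), and it lies in \(q'T\) exactly when \(q'\in qQ_{\alpha(\tau)}\).
\end{enumerate}
\end{lemma}

\begin{proof}
The infinite complex defined with \(H\) in place of \(Q\) is built by attaching copies of \(o\ast T\) one at a time along simplices, in order of word length. It has no squares, by Lemma~\ref{lem:glue}. A closed path in \(\widehat U\) through copies of \(v_1,\dots,v_l\) gives a relation \(q_1\cdots q_l=1\) with \(q_i\in Q_{\alpha(v_i)}\). For \(l\leq4\), Proposition~\ref{prop:products} lifts it to a closed path. So every \(4\)-cycle has a diagonal. The rest of (1) holds because the chambers are links of pairwise nonadjacent vertices.

The cosets \(qQ_\alpha\) are closed under nonempty intersection, by Proposition~\ref{prop:products}(1). Three of them that meet pairwise lift to three subtrees of the Cayley tree of \(H\) that meet pairwise, so they have a common element. By induction, any pairwise intersecting family of these cosets has a common element. This gives (2).
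\end{proof}

Ordinary cones create squares when they are attached to a larger complex. We use the following substitute. Let \(\Delta_j\) be a simplex with \(j\) ordered vertices.

\begin{defn}[Cone scheme]
A \emph{cone scheme} is a sequence of no-square complexes \(C_0,\dots,C_k\) with \(\dim C_j\leq j\), such that for \(j\geq1\) the complex \(C_j\) contains \(\partial C_j:=\Delta_j\cup C(\partial\Delta_j)\) as a convex subcomplex.

The notation is defined recursively. Let \(X\) be no-square with ordered vertices, and let \(Y\subseteq X\) be a subcomplex of dimension less than \(k\). Add to \(X\) a disjoint copy \(C(\varnothing)\) of \(C_0\). Then, for the nonempty simplices \(\delta\) of \(Y\) in order of increasing size, attach a copy \(C(\delta)\) of \(C_{|\delta|}\) along \(\delta\cup C(\partial\delta)\). The union of all these copies is \(C(Y)\).
\end{defn}

A vertex added for \(\delta\) is adjacent only to vertices of \(C(\delta)\) and to vertices added for simplices containing \(\delta\). So each attachment is along an induced subcomplex. By Lemma~\ref{lem:glue}, \(X\cup C(Y)\) is no-square and \(X\) is convex in it.

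\begin{lemma}\label{lem:pseudo}
There is a cone scheme \(D_0,D_1,\dots\) in which \(D_0\) is a point, \(D_1\) is an arc, \(D_2\) is a disc, and for each \(j\geq1\):
\begin{enumerate}
\item every \((j-1)\)-simplex of \(\partial D_j\) lies in exactly one \(j\)-simplex, and every other facet of a \(j\)-simplex lies in exactly two;
\item any two \(j\)-simplices are joined by a sequence of \(j\)-simplices in which consecutive terms share a facet;
\item the \(j\)-simplices can be oriented so that their sum \(d(\Delta_j)\) satisfies \(\partial d(\Delta_j)=\Delta_j-d(\partial\Delta_j)\), where \(d\) is extended linearly and \(d(\varnothing)=D_0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(D_1\) be a path of length three, so that \(\partial D_2\) is a \(7\)-cycle. For \(D_2\), take the vertex set \(\ZZ/14\), join vertices that differ by one or two, and add a centre joined to the odd vertices. The flag complex is a disc, and the even vertices span its boundary, which is convex. A \(4\)-cycle avoiding the centre lifts to \(\ZZ\), where the neighbours of its least vertex are adjacent. Two nonadjacent odd vertices have no even common neighbour. So there are no squares.

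Let \(j\geq3\) and \(T=\partial D_j\). By induction, each facet of a \((j-1)\)-simplex of \(T\) lies in exactly two such simplices, these simplices are connected as in (2), and their oriented sum \(z=\Delta_j-d(\partial\Delta_j)\) is a cycle. Form \(\widehat U\) with one generator \(s\) for each \((j-1)\)-simplex \(\sigma_s\) of \(T\). Put \(D_j=\widehat U-1o\), with \(\partial D_j=1T\).

By Lemma~\ref{lem:development}, \(\partial D_j\) is convex and \(q\sigma_s\) lies in exactly the chambers \(qT\) and \(qsT\). This gives (1). A finite connected Cayley graph has no cut vertex, which gives (2). Finally, let \(\chi\colon Q\to\{\pm1\}\) send every generator to \(-1\). The terms of \(\sum_q\chi(q)qz\) cancel in pairs, so \(-\sum_{q\neq1}\chi(q)\,qo\ast qz\) has boundary \(z\).
\end{proof}

The next definition is a special case of the systems of moves in \cite{JNW}.

\begin{defn}[Labelled complex]
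A \emph{labelled complex} is a no-square complex \(X\) in which each vertex has a label \(x^+\) or \(x^-\), where \(x\) is a \emph{variable}, such that adjacent vertices have different variables. A \emph{state} \(s\) assigns a sign to each variable. A vertex labelled \(x^\eps\) is \emph{present} if \(s(x)=\eps\), and a simplex is present if all of its vertices are. The present simplices form a subcomplex \(X_s\).
\end{defn}

We end the section with the results that convert information on states into finiteness properties. Let \(G\) act freely and cocompactly on a CAT(0) cube complex \(\cX\). Let \(f\colon\cX\to\mathbb R\) be affine on cubes, integer-valued on vertices, nonconstant on edges, and equivariant with respect to a nonzero homomorphism \(G\to\ZZ\) with kernel \(N\). Then \(N\) acts freely and cocompactly on each \(\cX_t=f^{-1}[-t,t]\). The \emph{ascending} (respectively \emph{descending}) link of a vertex is its link in the union of the cubes on which \(f\) is minimised (respectively maximised) there.

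\begin{prop}[{\cite[Section 2]{BB}, \cite[Theorems 2.2 and 3.2]{Brown}}]\label{prop:morse}
In this situation:
\begin{enumerate}
\item for \(0\leq t<t'\), the space \(\cX_{t'}\) is obtained from \(\cX_t\), up to homotopy, by successively coning off ascending and descending links;
\item if \(N\) is of type \(\FP_k(R)\), then for all \(i<k\) and all \(t\) there is \(t'>t\) such that \(\widetilde H_i(\cX_t;R)\to\widetilde H_i(\cX_{t'};R)\) is zero. If \(N\) is finitely presented and the \(\cX_t\) are connected, the same holds for \(\pi_1\).
\end{enumerate}
\end{prop}

\section{Finiteness properties of kernels}

Most of this section is spent building complexes that are contractible in every state.

\begin{defn}[Envelope]
An \emph{envelope} of a labelled complex \(X\) is a labelled complex \(L\) containing \(X\) as a convex subcomplex, such that \(L_s\) is contractible for every state \(s\), and no variable of \(X\) occurs in \(L-X\).
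\end{defn}

Write \((\mathrm E_n)\) for the statement that every labelled complex of dimension less than \(n\) has an envelope of dimension at most \(n\). Whenever we take an envelope, we choose the variables of \(L-X\) to be different from all those used so far.

\begin{lemma}\label{lem:base}
The statements \((\mathrm E_0)\) and \((\mathrm E_1)\) hold.
\end{lemma}

\begin{proof}
Two vertices labelled \(x^+\) and \(x^-\) form an envelope of the empty complex.

Now let \(X\) consist of vertices \(w_1,\dots,w_k\), and choose a prime \(p>\max\{k,256\}\). Partition \(\{1,2,4,\dots,128\}\) into four pairs \(c(\eps,\eta)\), indexed by pairs of signs. For \(i\in\ZZ/p\), take vertices \(u_i^\eps\) labelled \(x^\eps\) and \(v_i^\eta\) labelled \(y^\eta\). Join \(u_i^\eps\) to \(v_j^\eta\) when \(j-i\in c(\eps,\eta)\). This bipartite graph has no \(4\)-cycle, since a sum of two powers of \(2\) determines the summands.

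Each state gives a single cycle of length \(2p\), and the four cycles have no edges in common. Delete an edge from each. Finally, join \(w_i\) to \(u_i^+\) and \(u_i^-\). These two vertices are nonadjacent and have no other common neighbour, so the result is no-square. It contains \(X\) convexly and is a tree in every state.
\end{proof}

The next lemma kills top-dimensional homology, in such a way that the new top-dimensional simplices can be collapsed in all states at once.

\begin{lemma}\label{lem:fill}
Let \(n\geq2\) and let \(X\) be a labelled complex of dimension less than \(n\). Then \(X\) is convex in a labelled complex \(E\) of dimension at most \(n\), which has a subcomplex \(E^\circ\), obtained by removing all \(n\)-simplices and some \((n-1)\)-simplices, such that for every state \(s\):
\begin{enumerate}
\item \(X_s\to E_s\) is trivial on \(H_{n-1}\), and also on \(\pi_1\) if \(n=2\);
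\item \(E_s\) collapses to \(E^\circ_s\).
\end{enumerate}
\end{lemma}

\begin{proof}
Call the vertices of \(D_0\) and of the \(D_j-\partial D_j\), for \(1\leq j\leq n\), \emph{types}. Reserve \(n+1\) new variables for each type, and list all these variables as \(y_1,\dots,y_\ell\).

We first attach a binary tree of \(n\)-simplices to each \((n-1)\)-simplex \(F\) of \(X\). For each sequence of signs \(\eta=(\eta_1,\dots,\eta_j)\) with \(1\leq j\leq\ell\), add a vertex \(v_\eta\) labelled \(y_j^{\eta_j}\). List the vertices of \(F\) in a fixed order, followed by \(v_{\eta_1},v_{\eta_1\eta_2},\dots,v_\eta\). Attach the simplex spanned by the last \(n+1\) terms, and let \(F_\eta\) be its facet spanned by the last \(n\). Put \(F_\varnothing=F\).

For \(\eps\in\{\pm\}^\ell\), the \(n\)-simplices on the branch leading to \(F_\eps\) form a ball. Its boundary is the union of \(F\) and an \((n-1)\)-ball \(F^\eps\) with boundary \(\partial F\). The only simplex \(F_\eta\) contained in \(F^\eps\) is \(F_\eps\). Let \(X^\eps\) be obtained from \(X\) by replacing every \(F\) with \(F^\eps\). Form \(E\) by attaching a separate cone \(D(X^\eps)\) for each \(\eps\), using the scheme of Lemma~\ref{lem:pseudo}. By Lemma~\ref{lem:glue}, \(E\) is no-square and \(X\) is convex in it.

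Consider a vertex of \(D(X^\eps)\) added for a simplex \(\delta\). As \(|\delta|\leq n\), some variable \(y_j\) reserved for its type does not occur on \(\delta\). Label the vertex \(y_j^{\eps_j}\). Adjacent added vertices have different types, so \(E\) is a labelled complex.

Given \(s\), put \(\eps_j=s(y_j)\). The branch from each present \(F\) to \(F_\eps\) is present, so \(X_s\) can be homotoped into \(X^\eps_s\) within \(E_s\). All of \(D(X^\eps_s)\) is present, and any \((n-1)\)-cycle \(z\) of \(X^\eps_s\) bounds \(d(z)\). If \(n=2\), then \(D(X^\eps_s)\) is a topological cone. This proves (1).

For (2), we assign to each \(n\)-simplex a facet, its \emph{entrance}. The entrance of a tree simplex is the facet \(F_\eta\) along which it was attached. Next fix \(F\) and \(\eps\), and consider the \(n\)-simplices of \(D(F^\eps)\subseteq D(X^\eps)\). Call two of them adjacent if they share a facet that lies in no other \(n\)-simplex of \(E\). The resulting graph is connected, by Lemma~\ref{lem:pseudo} and because each interior \((n-2)\)-simplex of \(F^\eps\) lies in exactly two \((n-1)\)-simplices of \(X^\eps\). Choose a spanning tree rooted at the simplex containing \(F_\eps\). The entrance of the root is \(F_\eps\), and that of any other simplex is the facet it shares with its parent.

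Each entrance \(F_\eta\) with \(|\eta|<\ell\) is the entrance of two simplices, whose remaining vertices have opposite labels. Every other entrance \(e\) belongs to a single simplex \(e\ast v\). Enlarge \(E\) by attaching \(e\ast v'\), where \(v'\) is a new vertex with the label opposite to that of \(v\), and declare \(e\) to be its entrance. This preserves everything proved so far. In any state, the present \(n\)-simplices now correspond bijectively to the present entrances.

Order the entrances by listing first the \(F_\eta\) with \(|\eta|<\ell\) by length of \(\eta\), and then the others by depth in their spanning trees. If an \(n\)-simplex contains an entrance \(e\), then its own entrance is \(e\) or precedes \(e\). So we may collapse the present \(n\)-simplices through their entrances in this order. Statement (2) follows, with \(E^\circ\) obtained by removing all \(n\)-simplices and all entrances.
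\end{proof}

Envelopes of lower dimension let us push a complex off itself, relative to a subcomplex.

\begin{lemma}\label{lem:collar}
Assume \((\mathrm E_k)\) for all \(k<n\). Let \(X\) be a labelled complex of dimension at most \(n\), and \(A\subseteq X\) an induced subcomplex. Let \(X^\circ\subseteq X\) be a subcomplex of dimension less than \(n\) that contains every simplex meeting \(A\), and suppose that \(X^\circ_s\to X_s\) is a homotopy equivalence for all \(s\).

Then \(X\) is convex in a labelled complex \(X^+\) of dimension at most \(n\), whose new vertices have new variables, with the following property. The subcomplex \(T\) induced on \(A\) and the new vertices has dimension less than \(n\), and \(T_s\to X^+_s\) is a homotopy equivalence for all \(s\).
\end{lemma}

\begin{proof}
Run through the nonempty simplices \(\gamma\) of \(X^\circ-A\) in order of decreasing size. Let \(\Lambda(\gamma)\) be induced on those vertices, in \(A\) or already added, that are adjacent to all of \(\gamma\). Choose an envelope \(J(\gamma)\) of \(\Lambda(\gamma)\) of dimension at most \(n-|\gamma|\), and attach \(\gamma\ast J(\gamma)\) along \(\gamma\ast\Lambda(\gamma)\).

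To see that this is possible, let \(\tau\) be a nonempty simplex of \(\Lambda(\gamma)\). Either \(\tau\subseteq A\), in which case \(\gamma\cup\tau\in X^\circ\), or \(\tau\subseteq J(\gamma')\) for some \(\gamma'\supsetneq\gamma\). So \(\dim\Lambda(\gamma)<n-|\gamma|\), and \((\mathrm E_{n-|\gamma|})\) applies. By Lemma~\ref{lem:glue}, the result \(X^+\) is a labelled complex in which \(X\) is convex. The dimension bounds are immediate.

Let \(X'=T\cup\bigcup_\gamma\gamma\ast J(\gamma)\). We obtain \(X'_s\) from \(T_s\) by attaching \(\gamma\ast J(\gamma)_s\) along \(\partial\gamma\ast J(\gamma)_s\), for the present \(\gamma\) in order of increasing size. Both joins are contractible, so \(T_s\to X'_s\) is a homotopy equivalence. So is \(X'_s\to X^+_s\), because \(X^+=X\cup X'\) and \(X\cap X'=X^\circ\).
\end{proof}

We now come to the main construction.

\begin{prop}\label{prop:envelope}
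The statement \((\mathrm E_n)\) holds for every \(n\).
\end{prop}

\begin{proof}
By Lemma~\ref{lem:base}, we may take \(n\geq2\) and assume \((\mathrm E_k)\) for \(k<n\). There are four steps. The induction hypothesis lets us cone off all simplices of dimension at most \(n-2\). We then build a block \(Z\) that cones off one \((n-1)\)-simplex, provided it is also attached along a certain subcomplex \(T\). Next we find a complex containing enough copies of \(T\) for all of its own \((n-1)\)-simplices, and attach the blocks. Lastly we check contractibility.

\medskip
\underline{\emph{Step 1:}} the lower cones.

Define a cone scheme \(C_0,\dots,C_{n-1}\) by taking \(C_0\) to be an envelope of the empty complex, and \(C_j\) to be an envelope of \(\partial C_j\). Here the vertices of \(\Delta_j\) are given distinct variables that occur nowhere else. They may therefore be relabelled: for any labelled complex avoiding the other variables of the scheme, the attached cones are labelled and every \(C(\delta)_s\) is contractible.

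It follows that \(C(Y)_s\) is contractible for every subcomplex \(Y\) of dimension at most \(n-2\). Indeed, adding a simplex \(\delta\) to \(Y\) attaches \(C(\delta)_s\) along \(C(\partial\delta)_s\), so we may induct on the number of simplices.

\medskip
\underline{\emph{Step 2:}} the block.

Let \(\Delta=\Delta_n\), labelled with distinct new variables. Let \(A\) consist of two further isolated vertices, labelled \(a^+\) and \(a^-\) for a new variable \(a\). Put
\[
\Sigma=\Delta\cup C(\partial\Delta)\qquad\text{and}\qquad P=\Delta\cup C(\partial\Delta\cup A).
\]
If \(\Delta\) is not present, then \(P_s\) is contractible. If it is, then \(\Sigma_s\to P_s\) is a homotopy equivalence and \(\Sigma_s\simeq S^{n-1}\). Note that \(A_s\) is always one point, and that no vertex of \(\Sigma\) is adjacent to \(A\).

We apply Lemma~\ref{lem:collar} three times, always relative to \(A\). First apply it with \(X=X^\circ=P\), and call the resulting complexes \(Z_1\supseteq T_1\). For \(\gamma\subseteq\Sigma\) the complex \(J(\gamma)\) misses \(A\). The last paragraph of that proof, restricted to these \(\gamma\), shows that \(\Sigma_s\) can be homotoped into \((T_1-A)_s\) within \((Z_1)_s\).

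Let \(E\supseteq T_1-A\) be given by Lemma~\ref{lem:fill}. Apply Lemma~\ref{lem:collar} to \(T_1\cup E\), with subcomplex \(T_1\cup E^\circ\), to obtain \(Z_2\supseteq T_2\). Then apply it with \(X=X^\circ=T_2\) to obtain \(Z_3\supseteq T\). Set
\[
Z=Z_1\cup_{T_1}Z_2\cup_{T_2}Z_3\qquad\text{and}\qquad B=P\cup T.
\]
By Lemma~\ref{lem:glue}, \(Z\) is a labelled complex. We have \(\dim Z\leq n\), \(\dim T<n\) and \(P\cap T=A\). The variables of \(\Delta\) occur only on \(\Delta\), and those of \(T\) occur only on \(T\). For every state \(s\):
\begin{enumerate}
\item[(a)] \(T_s\to Z_s\) is a homotopy equivalence;
\item[(b)] \(\Sigma_s\to Z_s\) is trivial on \(H_{n-1}\), and also on \(\pi_1\) if \(n=2\).
\end{enumerate}
The vertices outside \(A\) lie in the four layers \(P-A\), \(E\), \(T_2-A\) and \(T-A\), and there are no edges between nonconsecutive layers. Moreover, the vertices of \(E-T_1\) have no neighbours in \(B\), and \(P\) is convex in \(Z_1\). Hence:
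\begin{enumerate}
\item[(c)] \(B\) is induced in \(Z\), and for each vertex of \(Z-B\), its neighbours in \(B\) either span a simplex or lie in \(T\).
\end{enumerate}

\medskip
\underline{\emph{Step 3:}} attaching the blocks.

Let \(X\) be a labelled complex of dimension less than \(n\), whose variables we may assume do not occur in \(Z\). Let \(t\) and \(m\) be the numbers of \((n-1)\)-simplices of \(T\) and \(X\), and choose \(r\) with \(2^r\geq t+m\). Form the complex \(U\) of Lemma~\ref{lem:development} with \(r\) generators for each simplex of \(T\), and give \(qv\) the label of \(v\).

Since \(Q\) maps onto \((\ZZ/2)^S\), each simplex of \(U\) lies in at least \(2^r\) chambers. The number of \((n-1)\)-simplices of \(X\sqcup U\) is therefore at most
\[
m+\frac{t|Q|}{2^r}\leq\frac{(m+t)|Q|}{2^r}\leq|Q|,
\]
which is the number of chambers. Let \(K=X\sqcup U\sqcup U'\), where \(U'\) is a second copy of \(U\). We can then assign distinct chambers \(T_\gamma\) to the \((n-1)\)-simplices \(\gamma\) of \(K\), using chambers of \(U'\) for simplices of \(X\sqcup U\), and chambers of \(U\) for simplices of \(U'\). Let \(A_\gamma\subseteq T_\gamma\) be the copy of \(A\).

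Put \(M=K\cup C(K^{(n-2)})\). As \(\gamma\) and \(T_\gamma\) lie in different summands of \(K\), the subcomplex
\[
B_\gamma=\gamma\cup C(\partial\gamma\cup A_\gamma)\cup T_\gamma
\]
is induced in \(M\). It is isomorphic to \(B\), with the same labels except on \(\gamma\). Attach to \(M\) a copy \(Z_\gamma\) of \(Z\) along each \(B_\gamma\), giving \(\Delta\) the labels of \(\gamma\), and call the result \(L\). The vertices of \(Z-\Delta\) adjacent to \(\Delta\) lie outside \(T\), so their variables do not occur in \(K\). Hence adjacent vertices of \(L\) have different variables.

By Lemma~\ref{lem:development}, the \(T_\gamma\) are convex in \(K\), and so in \(M\), and they meet pairwise in simplices. Thus \(L\) is no-square, by (c) and Lemma~\ref{lem:glue}. Since \(X\) is convex in \(M\) and misses every \(T_\gamma\), property (c) also shows that \(X\) is convex in \(L\). Clearly \(\dim L\leq n\), and the variables of \(X\) occur nowhere else.

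\medskip
\underline{\emph{Step 4:}} contractibility.

Fix a state \(s\). The complex \(M_s\) is obtained from the contractible complex \(C(K^{(n-2)})_s\) by attaching the present \((n-1)\)-simplices \(\gamma\) of \(K\). So it is homotopy equivalent to a wedge of \((n-1)\)-spheres \(z_\gamma\), one for each present \(\gamma\), where \(z_\gamma\) is carried by \(\gamma\cup C(\partial\gamma)_s\).

In any state of \(Z\), property (a) and excision give
\[
H_i(Z_s,B_s)\cong H_{i-1}(B_s,T_s)\cong H_{i-1}(P_s,A_s).
\]
This is \(\ZZ\) if \(i=n\) and \(\Delta\) is present, and is zero otherwise. In the former case, (b) provides a chain in \(Z_s\) whose boundary generates \(H_{n-1}(\Sigma_s)\), and this chain represents a generator. By excision, \(H_*(L_s,M_s)\) is therefore concentrated in degree \(n\), where it has a basis whose boundaries are the classes \(z_\gamma\). Hence \(L_s\) is acyclic.

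The complex \(B_s\) is the union of \(T_s\) and the connected complex \(P_s\) along a point. By (a), the map \(B_s\to Z_s\) is bijective on \(\pi_0\) and surjective on \(\pi_1\) at every basepoint. So \(\pi_1M_s\to\pi_1L_s\) is surjective. If \(n\geq3\), then \(\pi_1M_s\) is trivial. If \(n=2\), it is generated by the loops \(z_\gamma\), which die in \(L_s\) by (b). Thus \(L_s\) is acyclic and simply connected, and so it is contractible.
\end{proof}

It remains to deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the nonempty simplices \(\tau\) of \(Y\), in order of increasing size, use Proposition~\ref{prop:envelope} to attach an envelope \(L(\tau)\) of \(\bigcup_{\tau'\subsetneq\tau}L(\tau')\) of dimension at most \(\dim\tau\). By Lemma~\ref{lem:glue} the union \(L\) is a labelled complex, and \(\dim L\leq\dim Y\). Choose a map \(p\colon L\to Y\) sending each \(L(\tau)\) into \(\tau\). We have \(L(\tau)\cap L(\tau')=L(\tau\cap\tau')\), where \(L(\varnothing)\) is empty, and \(L(\tau)_s\) is contractible for \(\tau\neq\varnothing\). By induction on the number of simplices, \(p\) restricts to a homotopy equivalence \(L_s\to Y\) for every state \(s\).

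Let \(W=W_L\), which is hyperbolic, and let \(\cX\) be its Davis complex. This is a CAT(0) cube complex of dimension at most \(\dim Y+1\), with vertex set \(W\) and all vertex links equal to \(L\). Regard the set of states as a group under pointwise multiplication. Let \(c\) be the homomorphism from \(W\) to this group that sends each generator to the state that is negative exactly on its variable. Adjacent vertices have different variables, so \(G=\ker c\) acts freely and cocompactly on \(\cX\). This gives the bound on its cohomological dimension.

Orient the edge from \(w\) to \(wv\) upwards if \(v\) is present in the state \(c(w)\), and downwards otherwise. Multiplication by \(v\) changes the presence of \(v\) but not that of its neighbours. So this is well defined, and opposite sides of a square have the same orientation. As \(\cX\) is simply connected, there is a function \(f\) with \(f(1)=0\) that is affine on cubes and increases by one along upward edges. It is equivariant with respect to a homomorphism \(\phi\colon G\to\ZZ\).

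The ascending and descending links at \(w\) are \(L_{c(w)}\) and \(L_{-c(w)}\), and both are homotopy equivalent to \(Y\). They are nonempty, so there are vertices at every integer height, and \(\phi\) has infinite cyclic image. Let \(N=\ker\phi\).

By Proposition~\ref{prop:morse}(1) and contractibility of \(\cX\), if \(Y\) has no reduced \(R\)-homology in degrees below \(k\), or is \((k-1)\)-connected, then the same is true of \(\cX_0\). The group \(N\) acts freely and cocompactly on \(\cX_0\), which has dimension at most \(\dim Y\). This proves all four ``if'' statements.

For the converses, we observe that \(Y\) is a homotopy retract of \(\cX_t\) whenever \(t+\frac12\) is a positive integer. Indeed, choose a vertex \(w\) of height \(t+\frac12\). The level \(t\) contains a copy of its descending link. Radial projection \(\cX\setminus\{w\}\to L\), followed by \(p\), restricts to a homotopy equivalence from this copy to \(Y\).

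Now let \(i\) be least with \(\widetilde H_i(Y;R)\neq0\). By Proposition~\ref{prop:morse}(1), all the maps \(\widetilde H_i(\cX_t;R)\to\widetilde H_i(\cX_{t'};R)\) are surjective. Their targets are nonzero for arbitrarily large \(t'\), so none of them is zero. By Proposition~\ref{prop:morse}(2), \(N\) is not of type \(\FP_{i+1}(R)\). In the same way, if \(Y\) is connected but not simply connected, then \(N\) is not finitely presented. Together with the Hurewicz theorem, this proves the four ``only if'' statements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FP}]
Take \(Y\) to be an acyclic \(2\)-complex that is not simply connected, such as a spine of the Poincar\'e homology sphere. Then \(N\) is of type \(\FP\) and is not finitely presented. It acts freely on the acyclic \(2\)-complex \(\cX_0\) and is not free, so it has cohomological dimension two. The dimension of \(G\) is at most three, and equals three by Gersten's theorem.
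\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
Take \(Y\) to be an \(n\)-simplex, so that \(N\backslash\cX_0\) is a finite classifying space of dimension at most \(n\). A subcomplex \(Y'\subseteq Y\) determines an induced subcomplex of \(L\), and hence a special subgroup of \(W\). Its intersection with \(N\) is the kernel associated to \(Y'\). Taking \(Y'=\partial Y\) gives a subgroup of type \(\FP_{n-1}\) but not \(\FP_n\), so \(N\) has cohomological dimension \(n\). Taking \(Y'\) to be the boundary of a triangle gives a finitely generated subgroup of \(N\) that is not finitely presented.

Suppose that \(N\) is hyperbolic. Since \(G=N\rtimes\ZZ\) is torsion-free and contains no \(\ZZ^2\), the monodromy has no nontrivial periodic conjugacy class. A power of it preserves the conjugacy class of each one-ended free factor of \(N\). By \cite{Sela}, a torsion-free one-ended hyperbolic group that is not a surface group has either finite outer automorphism group or a nontrivial canonical cyclic JSJ splitting. In both cases each of its automorphisms has a nontrivial periodic conjugacy class. So \(N\) is a free product of free and surface groups. All finitely generated subgroups of such a group are finitely presented, a contradiction.

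The last statement is the case \(n=2\), as hyperbolic groups contain no Baumslag--Solitar groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embed}]
Label the nerve of the given group with distinct variables, and let \(L\) be an envelope of it. The given group is a special subgroup of the hyperbolic group \(W_L\). The height function in the proof of Theorem~\ref{thm:main} has contractible ascending and descending links for this \(L\), so its kernel is of type \(\F\).
\end{proof}

\end{document}
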